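# Forest Spanners: Exact Parallel and Distributed Shortest Paths in Minor-Free Digraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

A *forest spanner* of a weighted digraph is a small family of directed subforests such that every shortest path can be replaced, with a small loss in length, by a few paths of these forests. It is a transitive-closure spanner whose shortcuts are laid out inside the graph. We use forest spanners to remove the transitive-closure bottleneck for all digraphs that exclude a fixed minor. Our algorithms are randomized, and edge lengths are nonnegative, polynomially bounded integers.

**Parallel algorithms.** We compute exact single-source distances in $K_h$-minor-free digraphs with $n\cdot\mathrm{poly}(h,\log n)$ work and $\mathrm{poly}(h,\log n)$ depth. Near-linear work with polylogarithmic depth has been known for planar digraphs since the early 1990s. For minor-free digraphs it was open even for reachability.

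**Distributed algorithms.** The same algorithm takes $D\cdot\mathrm{poly}(h,\log n)$ CONGEST rounds in a network of diameter $D$. For fixed $h$ this is optimal up to logarithmic factors. It improves the $\tilde O(D^2)$ bound of Li and Parter, which applies only to planar networks.

**Structural bounds.** Every $K_h$-minor-free digraph has, at each distance scale, a forest spanner with $\mathrm{poly}(h,\log n)$ forests. The proof is elementary and does not use the graph minor structure theorem.

## 1 Introduction

A *$k$-transitive-closure-spanner* ($k$-TC-spanner) of a digraph has the same reachability relation as the digraph and joins every reachable pair by a path of at most $k$ edges [BGJ+08]. Given a sparse TC-spanner with small $k$, breadth-first search solves reachability with little work and little depth. But the usual constructions of TC-spanners begin by solving reachability. For general digraphs, no algorithm with near-linear work and polylogarithmic depth is known. This is the *transitive-closure bottleneck* [KK93].

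Bhattacharyya, Grigorescu, Jung, Raskhodnikova and Woodruff [BGJ+08] proved that digraphs excluding a fixed minor have 2-TC-spanners with $O(n\log^2 n)$ edges. Their construction deletes a few paths of a spanning tree, rebuilds the tree in what remains, and connects every vertex to the deleted paths. It is sequential, and they do not consider parallel or distributed computation. We turn their strategy into a procedure that needs only short searches. To do so, we store shortcuts in a form that remains usable when vertices are deleted.

**Definition 1.1 (Forest spanner).** Let $G$ be a digraph with positive edge lengths. A *forest* of $G$ is a subgraph consisting of vertex-disjoint rooted trees, directed either all towards their roots (an *in-forest*) or all away from them (an *out-forest*).

Given a family $\mathcal F$ of forests, a *hop* is a single vertex, an edge of $G$, or a directed path in a member of $\mathcal F$. A *$k$-hop walk* is a directed walk that is a concatenation of at most $k$ hops. The family is a **$(\Delta,\sigma)$-forest spanner with hop bound $c$** if:

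1. Every directed path in a member of $\mathcal F$ has length at most $4\Delta$.
2. If $d(u,v)\le\Delta$, then some $c$-hop walk from $u$ to $v$ has length at most $d(u,v)+\sigma$.

A subpath of a hop is a hop. Hence a subwalk of a $k$-hop walk is a $k$-hop walk.

### 1.1 Related Work

Thorup conjectured that every digraph can be shortcut to polylogarithmic diameter by doubling its number of edges, and proved this for planar digraphs [Tho92, Tho95]. Hesse [Hes03] refuted the conjecture. A version that allows Steiner vertices [BFP+25] was recently refuted as well [BFH+26]. So shortcutting can remove the bottleneck only for restricted classes of graphs.

**Parallel algorithms.** For planar digraphs, near-linear work and polylogarithmic depth were achieved by Kao and Klein [KK93] for reachability and by Klein and Subramanian [KS93] for shortest paths. Given a decomposition by $O(\sqrt n)$-size separators, which minor-free graphs admit, Cohen [Coh96] achieves polylogarithmic depth with $\tilde O(n^{3/2})$ work for distances and $\tilde O(n^{\omega/2})$ work for reachability. Here $\omega$ is the matrix multiplication exponent.

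With near-linear work, algorithms for general digraphs have depth $n^{1/2+o(1)}$ [JLS19, RHM+23, CF23]. The improvement in [ABPS26] applies to non-sparse graphs. Kogan and Parter [KP26] solve reachability in polylogarithmic depth, with work governed by the size of the transitive closure, which can be quadratic even for a path.

**Distributed algorithms.** Shortest paths in general networks require $\tilde\Omega(\sqrt n+D)$ rounds [DHK+12]. In planar networks, Li and Parter [LP19] compute exact distances in $\tilde O(D^2)$ rounds, and Parter [Par20] solves directed reachability in $\tilde O(D)$ rounds. In minor-free networks, $\tilde O(D)$ rounds are known for $(1+\epsilon)$-approximate *undirected* distances [RGH+22].

### 1.2 Our Contributions

**Theorem 1.2.** *Let $G$ be an $n$-vertex digraph whose underlying undirected graph is $K_h$-minor-free, with integer edge lengths in $[0,n^{O(1)}]$, and let $s$ be a vertex. With high probability, the exact distances from $s$ and a shortest-path tree can be computed*

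- *(a) on a PRAM, with $n\cdot\mathrm{poly}(h,\log n)$ work and $\mathrm{poly}(h,\log n)$ depth;*
- *(b) in $D\cdot\mathrm{poly}(h,\log n)$ CONGEST rounds, where the network is the underlying undirected graph and has diameter $D$.*

The algorithm is given $h$, but no embedding or decomposition. We have not optimized the polynomials. Table 1 compares the theorem with the best earlier bounds known to us.

| Setting (fixed $h$) | Implied by previous work | This paper |
|---|---|---|
| Minor-free reachability: work at polylog depth | $\tilde O(n^{\omega/2})$, given separators [Coh96] | $\tilde O(n)$ |
| Minor-free distances: work at polylog depth | $\tilde O(n^{3/2})$, given separators [Coh96] | $\tilde O(n)$ |
| Minor-free distances: depth at near-linear work | $n^{1/2+o(1)}$ [RHM+23, CF23] | $\mathrm{polylog}\,n$ |
| Planar distances: rounds | $\tilde O(D^2)$ [LP19] | $\tilde O(D)$ |
| Minor-free distances: rounds | $\tilde O(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ [RHM+23, CF23] | $\tilde O(D)$ |

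*Table 1: Summary of results on exact single-source problems.*

**Techniques.** The strategy of deleting tree paths and rebuilding the tree comes from [BGJ+08], which builds on [Tho04, AG06]. Several other ingredients are also borrowed:

- Building shortcuts scale by scale with short searches follows Cohen [Coh00] and Fineman [Fin18].
- Our clustering is that of Miller, Peng and Xu [MPX13].
- Extracting a clique minor from random paths is due to Korhonen and Lokshtanov [KL24]. Bonnet et al. [BKL+25] apply it to a sequence of search trees to find separators.
- Connecting vertices to a directed path by bisection is due to Thorup [Tho04].
- Passing from approximate to exact distances follows [KS93, RHM+23].

What is new is a construction that takes a forest spanner and returns one for twice the distance, *with no growth in the number of forests or hops*. It rests on a separator made of randomly sampled hops and on a version of bisection whose subproblems are vertex-disjoint.

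### 1.3 Applications of Forest Spanners

Besides Theorem 1.2, we obtain a parallel and weighted counterpart of the TC-spanners of [BGJ+08].

**Corollary 1.3.** *Let $G$ be as in Theorem 1.2, with positive lengths, and let $0<\epsilon<1$. With $n\cdot\mathrm{poly}(h,\log n,1/\epsilon)$ work and $\mathrm{poly}(h,\log n,1/\epsilon)$ depth, one can add weighted edges to $G$ that change no distance, so that with high probability every reachable pair has a $(1+\epsilon)$-approximate shortest path with $O(\epsilon^{-1}\log^4 n)$ edges. In particular, this builds an $O(\log^4 n)$-TC-spanner.*

*Organization.* Section 2 derives Theorem 1.2 from forest spanners, and Section 3 constructs them. Appendices A–D contain the remaining proofs.

*Notation.* Edge lengths are $w(u,v)$, the length of a walk $P$ is $\mathrm{len}(P)$, and $d$ is the directed distance. Components and connectivity refer to the underlying undirected graph. A hop or walk is *inside* a set if all its vertices belong to the set. We assume $h\ge3$ and put $\lambda=\lceil\log_2 n\rceil+1$. A quantity is *small* if it is polynomial in $h$, $\log n$ and the inverse of the accuracy parameter at hand.

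## 2 Overview of the Shortest-Path Algorithm

We describe one algorithm for both models, in the style of the minor-aggregation model [ZGY+22]. Every vertex stores a small number of bits. A *step* consists of a small local computation and one of two operations:

- Every edge computes values from the data of its ends, and every vertex learns the minimum or sum over its incident edges.
- A set of edges is selected, and every vertex learns the minimum or sum of the values in its component of the selected subgraph.

**Fact 2.1.** *In a $K_h$-minor-free graph, a step takes $n$ times a small amount of work and small depth on a PRAM. With high probability, it takes $D$ times a small number of CONGEST rounds.*

Indeed, every minor of the graph has edge density $\delta=O(h\sqrt{\log h})$ [Kos84]. The PRAM bound then follows from parallel connectivity [SV82] and sorting. For CONGEST, Ghaffari and Haeupler [GH21] show that one can aggregate simultaneously within any vertex-disjoint connected parts in $\tilde O(\delta D)$ rounds. The components of a subgraph are identified by $O(\log n)$ such aggregations [GH16].

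It therefore suffices to use a small number of steps. A hop may have many edges, but it can be crossed in few steps.

**Lemma 2.2 (Relaxation Lemma).** *Suppose we are given a small family of forests, disjoint vertex sets called parts, and vertex labels $y$. In a small number of steps, with high probability, every vertex $u$ in a part can find a hop $P$ from $u$ to some $z$, inside its part, that minimizes $\mathrm{len}(P)+y(z)$. The same holds for hops into $u$, and with $\mathrm{len}(P)$ scaled by a common factor or replaced by $1$.*

Applying the lemma $k$ times minimizes over $k$-hop walks. Our main technical result is the following.

**Theorem 2.3.** *Let $G$ be $K_h$-minor-free with integer lengths in $[1,n^{O(1)}]$. Let $1\le\Delta\le n^{O(1)}$ be a power of two and let $1/\gamma$ be a positive integer. In a small number of steps one can compute a small family of forests that, with high probability, is a $(\Delta,\gamma\Delta)$-forest spanner with hop bound $O(\gamma^{-1}\log^3 n)$.*

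Using the spanners from the largest scale down to the smallest, we get distance estimates that satisfy a relaxed triangle inequality on every edge.

**Lemma 2.4 (Potential Lemma).** *For $G$ as in Theorem 2.3, in $\mathrm{poly}(h,\log n)$ steps one can compute, with high probability, a function $\varphi:V\to\mathbb Z\cup\{\infty\}$ such that $\varphi(s)=0$, $\varphi(v)\ge d(s,v)$ for every vertex $v$, and $\varphi(v)\le\varphi(u)+3w(u,v)$ for every edge $(u,v)$.*

*Proof of Theorem 1.2.* Put $w_0=nw+1$. Shortest paths for $w_0$ are shortest for $w$, and the distances $d_0$ under $w_0$ satisfy $d=\lfloor d_0/n\rfloor$. The function in Lemma 2.4 is finite exactly on the vertices reachable from $s$, so we may discard all other vertices from the input.

Given $w_t$ with distances $d_t$, compute $\varphi_t$ by Lemma 2.4 and set
$$w_{t+1}(u,v)=4w_t(u,v)+\varphi_t(u)-\varphi_t(v).$$
These lengths are integers, and $w_{t+1}\ge w_t\ge1$. Moreover,
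$$d_{t+1}(s,v)=4d_t(s,v)-\varphi_t(v)\le 3d_t(s,v).$$
Since $\varphi_t\le3d_t(s,\cdot)\le3^{t+1}d_0(s,\cdot)$, the lengths stay polynomially bounded for $O(\log n)$ iterations. After $N$ iterations,
$$d_0(s,v)=\sum_{t<N}\frac{\varphi_t(v)}{4^{t+1}}+\frac{d_N(s,v)}{4^N}.$$
The last term is at most $(3/4)^Nd_0(s,v)$, which is less than $1$ for a suitable $N=O(\log n)$. Rounding the sum up gives $d_0(s,v)$.

Finally, every $v\ne s$ selects an incoming edge that is tight for $d_0$. These edges form a tree because $w_0$ is positive. Fact 2.1 gives both bounds. ∎

## 3 Overview of the Forest Spanner Construction

Let $1/\epsilon$ be a positive integer. The following parameters do not depend on the scale $\Delta$:
$$B=12\lambda/\epsilon,\qquad c=4\lambda(B+1)+1,\qquad \rho=2c+1,$$
$$R=3\tbinom h2,\qquad T=R\lambda,\qquad p=\frac1{8\rho T},$$
$$M=\Big\lceil\frac{10\ln n}{p}\Big\rceil,\qquad \eta=\frac1{4MR^2},\qquad q=\Big\lceil\frac{10\ln n}{\eta}\Big\rceil .$$
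For a constant $a\ge3$ that controls the error probability, let
$$K=a\lambda\cdot T\cdot qM\cdot(B+1)\cdot\big(2\lambda(B+1)+1\big).$$
All of these parameters, as well as $1/p$ and $1/\eta$, are small. If $K>n$, we can afford to run Bellman–Ford from every vertex. The resulting $n$ trees, truncated at depth $\Delta$, satisfy Theorem 2.3. So **we assume $K\le n$.**

**Lemma 3.1 (Doubling Lemma).** *Let $\mathcal F$ be a $(\Delta,\sigma)$-forest spanner of $G$ with at most $K$ forests, hop bound $c$, and $\sigma\le\Delta$. In a small number of steps one can compute at most $K$ forests that, with high probability, form a $(2\Delta,\,2\sigma+\epsilon\Delta)$-forest spanner with hop bound $c$.*

*Proof of Theorem 2.3.* Let $\Delta=2^i$ and take $\epsilon=\gamma/(i+1)$. Since lengths are at least $1$, the empty family is a $(1/2,0)$-forest spanner. Apply Lemma 3.1 $i+1$ times. The error at scale $2^j$ is $(j+1)\epsilon2^{j-1}\le\gamma2^j$, and $c=O(\gamma^{-1}\log^3 n)$. ∎

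### 3.1 The Construction and its Motivation

From now on, hops refer to the given family $\mathcal F$ unless we say otherwise. Put $\theta=4\Delta/B=\epsilon\Delta/(3\lambda)$.

Suppose $d(u,v)\le2\Delta$. A shortest $u$–$v$ path splits into two paths of length at most $\Delta$ and at most one edge. Hence there is a $\rho$-hop walk $Q_{uv}$ from $u$ to $v$ with
$$\mathrm{len}(Q_{uv})\le d(u,v)+2\sigma\le4\Delta.$$
We fix these walks for the analysis.

The construction of [BGJ+08] needs reachability in graphs from which separators have been deleted. The old spanner does not provide this, because deleting vertices can destroy its short walks. However, we only have to serve the walks $Q_{uv}$. As long as $Q_{uv}$ avoids the deleted vertices, it is still a $\rho$-hop walk, and a short search can follow it. When it first meets a deleted path, we reroute it along that path.

**Fragmentation.** A *cluster* is a connected vertex set $C$. A *chain* in $C$ is a sequence of hops inside $C$, each traversed in either direction, with each hop starting where the previous one ends. Let $\delta_C(u,v)$ be the least number of hops in a chain from $u$ to $v$. This is a metric on $C$.

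> **Fragment$(C)$**
>
> 1. Every $z\in C$ independently draws an integer $g_z\ge0$ with $\Pr[g_z\ge k]=(1-p)^k$, and truncates it to at most $M$. Every $v\in C$ chooses the $z$ that maximizes $g_z-\delta_C(z,v)$, breaking ties by identifier. A *piece* is a component of the subgraph induced by the vertices that make the same choice.
> 2. Let $C^*$ be a largest piece, and let $z^*$ be the choice of its vertices. For every $x\in C^*$, fix a chain $W_x$ in $C$ from $x$ to $z^*$ with at most $M$ hops.
> 3. Sample $q$ vertices $x$ of $C^*$ uniformly and independently. The *separator* is the union of their chains $W_x$.
> 4. Delete the separator. The components of what remains of each piece are the *children* of $C$.

The chains in step 2 exist because $g_{z^*}-\delta_C(z^*,x)\ge g_x\ge0$. For $x=z^*$, the chain is the single-vertex hop.

**Connecting to the separator.** The separator consists of at most $qM$ hops. Cut each of them into *segments* by grouping its vertices according to $\lfloor \ell/\theta\rfloor$, where $\ell$ is the length of the hop up to that vertex. A segment is a directed path of length less than $\theta$. A hop gives at most $B+1$ segments, since it is a vertex, an edge, or a path of length at most $4\Delta$.

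**Lemma 3.2 (Connection Lemma).** *Let $S=(p_1,\dots,p_m)$ be a directed path inside a cluster $C$. In a small number of steps one can compute at most $\lambda(B+1)$ in-forests inside $C$, whose directed paths have length at most $8\Delta$, with the following property.*

*Suppose a $\rho$-hop walk inside $C$ leads from $u$ to $p_i$ and has length $r\le4\Delta$. Then for some $j\le i$ there is a walk from $u$ to $p_j$ that has length at most $r+\lambda\theta$ and consists of at most $2\lambda(B+1)$ hops of the new forests.*

*Disjoint clusters can be processed simultaneously.*

Reversing all edges gives a mirror statement. It produces out-forests and replaces a walk from $p_i$ to $v$ by a walk from some $p_k$ with $k\ge i$. The number of *new* hops does not depend on $\rho$, which is why the hop bound does not grow.

**One trial.** Start with the components of $G$ as clusters, and perform $T$ rounds. In each round, do the following for all clusters $C$ simultaneously:

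1. Run Fragment$(C)$.
2. For each segment $S$ of the separator, output $S$ as a forest, together with the forests that Lemma 3.2 and its mirror give for $C$ and $S$.
3. Replace $C$ by its children.

The clusters of a round are disjoint, so forests with the same serial number in different clusters merge into one forest. The new family is the union of the outputs of $a\lambda$ independent trials. It has at most $K$ forests, and their directed paths have length at most $8\Delta=4\cdot2\Delta$.

### 3.2 Path Analysis

**Lemma 3.3 (Padding Lemma).** *A fixed $\rho$-hop walk inside $C$ lies in a single piece with probability at least $1-2\rho p-n^{-9}$.*

**Lemma 3.4 (Halving Lemma).** *With probability at least $1-3n^{-5}$, a trial has the following property. For every cluster $C$, every descendant of $C$ that arises $R$ rounds later has at most $|C|/2$ vertices.*

Lemma 3.4 is the only place in the construction where the excluded minor is used. After a round, every surviving hop meets few of that round's chains. If a large cluster survived $R$ rounds, random chains from different rounds would be disjoint often enough to form a $K_h$ minor.

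*Proof of Lemma 3.1.* Appendix C implements Fragment in a small number of steps, so it remains to prove property 2 of Definition 1.1. Fix $Q=Q_{uv}$ and one trial.

Initially $Q$ is inside a cluster. If it lies in one piece and avoids the separator, it is inside a child. By Lemma 3.3, the probability that $Q$ is ever split between pieces is at most $T(2\rho p+n^{-9})\le\frac14+n^{-8}$. By Lemma 3.4, no cluster remains after $T=R\lambda$ rounds, except with probability $3n^{-5}$. So with probability at least $1/2$, there is a round in which $Q$ is inside a cluster $C$ and meets a segment $S$ of its separator, say at $p_i$.

Split $Q$ at $p_i$ into two $\rho$-hop walks. Lemma 3.2 and its mirror replace them by a walk from $u$ to $p_j$ and a walk from $p_k$ to $v$, where $j\le i\le k$. Join these along $S$, using one more hop. The result has at most $4\lambda(B+1)+1=c$ new hops, and its length is at most
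$$\mathrm{len}(Q)+2\lambda\theta+\theta\le d(u,v)+2\sigma+\epsilon\Delta .$$
All $a\lambda$ trials fail for this pair with probability at most $n^{-a}$. A union bound over the pairs completes the proof. ∎

## A Missing Details from Sections 1 and 2

### A.1 Relaxing Hops

A *sweep* of a rooted forest computes, at every vertex, the minimum or sum of given values over its ancestors or over its descendants. A vertex counts as its own ancestor and descendant. The following is standard tree contraction.

**Claim A.1.** *With high probability, a sweep takes $O(\log n)$ steps.*

*Proof.* Maintain a partition of the forest into connected groups, starting with singletons. In each phase every group flips a coin. A group $X$ with tails merges into the group that contains the parent of its top vertex, provided that group has heads. Each remaining edge is contracted with probability $1/4$. So after $O(\log n)$ phases the groups are the trees, with high probability.

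For ancestors, every vertex maintains the aggregate over its ancestors within its group. When $X$ merges, its top vertex reads the aggregate of its parent and announces it in $X$.

For descendants, undo the phases in reverse order. When $X$ is detached, combine the aggregate of the current values in $X$ into the value of the parent of its top vertex. For every $v$, this preserves the aggregate of the current values over the descendants of $v$ within its group. At the end, the groups are singletons. ∎

*Proof of Lemma 2.2.* Edges are handled in one step. In each forest, drop the edges that are not inside a part, and compute weighted depths $\mathrm{dep}$ by a sweep. In an in-forest, the required minimum is
$$\mathrm{dep}(u)+\min_{z\text{ ancestor of }u}\big(y(z)-\mathrm{dep}(z)\big).$$
In an out-forest, it is
$$-\mathrm{dep}(u)+\min_{z\text{ descendant of }u}\big(y(z)+\mathrm{dep}(z)\big).$$
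Each takes one more sweep. Appending identifiers to the labels reveals a minimizing hop, which we name by its forest and its two ends. The variants are handled in the same way. ∎

### A.2 Parallel Construction of TC-Spanners

*Proof of Corollary 1.3.* Apply Theorem 2.3 with $\gamma=1/\lceil2/\epsilon\rceil$ at all $O(\log n)$ scales. In each forest, use pointer jumping to join every vertex to its $2^j$-th ancestor, for all $j$. Direct each new edge as in the forest, and give it the length of the corresponding path. No distance changes, and every hop can now be crossed using at most $\lambda$ edges. A pair with $2^{i-1}<d(u,v)\le2^i$ is served at scale $2^i$, with error $\gamma2^i\le\epsilon\, d(u,v)$. ∎

## B From Forest Spanners to Potentials

*Proof of Lemma 2.4.* Choose $J=O(\log n)$ such that $2^J$ bounds all finite distances, and put $\gamma=1/(4J+4)$. For $0\le i\le J$, compute a $(2^i,\gamma2^i)$-forest spanner. Let $\hat d_i(u,v)$ be the least length of a $u$–$v$ walk within its hop bound. Then $\hat d_i\ge d$ and $\hat d_i(v,v)=0$. Also $\hat d_i(u,v)\le d(u,v)+\gamma2^i$ whenever $d(u,v)\le2^i$.

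Put $\alpha_i=1+4\gamma(J-i)$, which lies in $[1,2]$. Let $x_{J+1}$ be $0$ at $s$ and $\infty$ elsewhere. For $i=J,\dots,0$, use Lemma 2.2 to compute
$$x_i(v)=\min_z\big(x_{i+1}(z)+\alpha_i\hat d_i(z,v)\big).$$
Then $x_i\le x_{i+1}$, $x_i(s)=0$ and $x_i\ge d(s,\cdot)$. We claim that for all $u,v$,
$$x_i(v)\le x_i(u)+\alpha_i\,d(u,v)+2\gamma2^i. \tag{1}$$
We may assume that the right side is finite. For $i=J$,
$$x_J(v)\le d(s,v)+\gamma2^J\le x_J(u)+d(u,v)+\gamma2^J.$$

For $i<J$, let $z$ attain the minimum defining $x_i(u)$, and put $\ell=d(z,u)+d(u,v)$. Then $d(z,v)\le\ell$ and
$$x_{i+1}(z)+\alpha_i\ell\le x_i(u)+\alpha_id(u,v).$$
If $\ell\le2^i$, then $x_i(v)\le x_{i+1}(z)+\alpha_i(\ell+\gamma2^i)$, which gives (1). If $\ell>2^i$, apply (1) at level $i+1$ to the pair $z,v$:
$$x_i(v)\le x_{i+1}(v)\le x_{i+1}(z)+(\alpha_i-4\gamma)\ell+4\gamma2^i\le x_{i+1}(z)+\alpha_i\ell.$$
This again gives (1).

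For an edge $(u,v)$, inequality (1) at $i=0$ and $w(u,v)\ge1$ yield $x_0(v)\le x_0(u)+3w(u,v)$. Take $\varphi=\lceil x_0\rceil$. All finite labels are polynomially bounded multiples of $1/(J+1)$, so they have $O(\log n)$ bits. ∎

## C Fragmenting Minor-Free Digraphs

**Implementation.** We apply Lemma 2.2 with the clusters as parts, with unit cost per hop, and in both directions.

For step 1, propagate pairs (score, identifier) for $M$ iterations. This suffices because every vertex is within $M$ hops of its choice. Pieces and their sizes are found by aggregation.

For step 2, run $M$ iterations of breadth-first search from $z^*$ in the metric $\delta_C$. Every other vertex reached stores a hop to a vertex that is one closer to $z^*$. These pointers define the chains $W_x$.

For step 3, draw a random rank in $C^*$ and locate that vertex by binary search on identifiers. Follow its at most $M$ pointers, announcing each hop in $C$. A forest hop consists of the ancestors of its lower end that are descendants of its upper end. So a constant number of sweeps marks its vertices and gives their positions and segments. Repeat this $q$ times. The total number of steps is small.

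*Proof of Lemma 3.3.* Truncation changes some $g_z$ with probability at most $n(1-p)^M\le n^{-9}$, so consider untruncated values. Let $u$ be the first vertex of the walk. Every vertex $v$ of the walk has $\delta_C(u,v)\le\rho$.

For $z\in C$, condition on all the other values, and let $\tau_z\ge0$ be the least value of $g_z$ for which $u$ chooses $z$. Moving from $u$ to $v$ changes every score by at most $\rho$. So if $g_z\ge\tau_z+2\rho$, the whole walk chooses $z$. Moreover,
$$\Pr[g_z\ge\tau_z+2\rho]=(1-p)^{2\rho}\Pr[g_z\ge\tau_z].$$
The events $g_z\ge\tau_z$, for $z\in C$, partition the probability space. Hence the whole walk makes the same choice with probability at least $(1-p)^{2\rho}\ge1-2\rho p$. Being connected, it then lies in one piece. ∎

*Proof of Lemma 3.4.* In an execution of Fragment$(C)$, call a hop inside $C$ *heavy* if it shares a vertex with $W_x$ for more than $\eta|C^*|$ vertices $x\in C^*$. This is determined before step 3. A heavy hop avoids the separator with probability at most $(1-\eta)^q\le n^{-10}$.

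There are at most $n+n^2+Kn^2\le3n^3$ hops, and a trial has at most $nT\le n^2$ executions. So with probability at least $1-3n^{-5}$, every heavy hop meets the separator in every execution. Assume that this holds.

Suppose that $C_0,C_1,\dots,C_R$ are clusters, each a child of the previous one, with $|C_R|>|C_0|/2$. For $j<R$, the piece containing $C_{j+1}$ has more than half of the vertices of $C_j$, so it is $C_j^*$. Thus
$$C_R\subseteq C_j^*\qquad\text{and}\qquad|C_j^*|<2|C_R|.$$
Write $W^j_x$ for the chains of Fragment$(C_j)$.

**Random embedding.** Let $H$ be $K_h$ with every edge subdivided twice. It has $R$ edges $e_0,\dots,e_{R-1}$. Map each vertex $\alpha$ of $H$ to an independent uniform vertex $x_\alpha\in C_R$. For $e_j=\alpha\beta$, let
$$\Pi_j=W^j_{x_\alpha}\cup W^j_{x_\beta}.$$
This is a connected subgraph inside $C_j$. It contains $x_\alpha$ and $x_\beta$ and is a union of at most $2M$ hops.

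Let $i<j$, and suppose that $e_i$ and $e_j$ have no common end. Condition on the images of the ends of $e_j$, which fixes $\Pi_j$. Each hop of $\Pi_j$ is inside $C_j\subseteq C_{i+1}$. It therefore avoids the separator of $C_i$ and is not heavy for $C_i$. So it meets $W^i_x$ for at most $\eta|C_i^*|<2\eta|C_R|$ vertices $x\in C_R$. The images of the two ends of $e_i$ are still uniform in $C_R$, and hence
$$\Pr[\Pi_i\text{ meets }\Pi_j]\le2\cdot2M\cdot2\eta=2/R^2.$$
There are fewer than $R^2/2$ such pairs. So for some outcome, $\Pi_i$ and $\Pi_j$ are vertex-disjoint whenever $e_i$ and $e_j$ have no common end.

**The minor.** For a vertex $\alpha$ of $K_h$, let $Y_\alpha$ be the union of the $\Pi_j$ over the edges $e_j$ of $H$ at $\alpha$. Each $Y_\alpha$ is connected, and these $h$ subgraphs are pairwise disjoint.

For an edge $\alpha\beta$ of $K_h$, consider the subgraph $\Pi_j$ of its middle edge in $H$. It meets $Y_\alpha$ and $Y_\beta$. It is disjoint from all other sets $Y$ and from the subgraphs of all other middle edges. Inside it, choose a minimal path from $Y_\alpha$ to $Y_\beta$. The sets $Y_\alpha$ and these paths form a $K_h$ minor of $G$, a contradiction. ∎

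## D Connecting a Cluster to a Directed Path

We first show that a search through the old hops yields a single new forest.

**Claim D.1 (Search).** *Given disjoint parts and initial labels $y_0\ge0$, let $y(x)$ be the minimum of $\mathrm{len}(P)+y_0(z)$ over all $\rho$-hop walks $P$ from $x$ to some $z$ inside the part of $x$. In a small number of steps one can compute $y$ and an in-forest on $\{x:y(x)\le8\Delta\}$ with the following property. Each tree is inside one part, and the path from $x$ to its root $x'$ has length at most $y(x)-y_0(x')$.*

*Proof.* Compute $y$ by applying Lemma 2.2 $\rho$ times. A vertex with $y(x)=y_0(x)$ is a root. Otherwise, an optimal walk from $x$ has a first edge $(x,z)$. The rest of that walk is a $\rho$-hop walk, so $y(z)+w(x,z)\le y(x)$.

Let $x$ choose as its parent any out-neighbor in its part that satisfies this inequality. Lengths are positive, so $y$ strictly decreases along parent edges, and they form a forest. Summing the inequalities along a path gives the bound. ∎

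*Proof of Lemma 3.2.* Let $L=\lambda-1$, so that $m\le2^L$. For $0\le t\le L$, divide $\{1,\dots,2^L\}$ into $2^t$ equal intervals, called the *level-$t$ blocks*. Let $\mathrm{end}_t(i)$ be the last index of the level-$t$ block containing $i$.

Every vertex $x\in C$ stores a list of *records* $(j,\ell)$. A record asserts that $x$ can reach one of $p_1,\dots,p_j$ within length $\ell$, using few hops of the new forests. Define
$$A_x(j)=\min\{\ell:\ x\text{ stores }(j',\ell)\text{ for some }j'\le j\},$$
with $\min\emptyset=\infty$. This function is nonincreasing in $j$, and it can only decrease as records are added.

> **Connect$(C,S)$**
>
> 1. Each $p_i$ stores $(i,0)$.
> 2. Run Search with the single part $C$, where $y_0$ is $0$ on $S$ and $\infty$ elsewhere. Each $x$ with $y(x)\le8\Delta$ stores $(2^L,y(x))$.
> 3. For $t=0,\dots,L-1$, and within each $t$ for $b=0,\dots,B$, perform *pass $(t,b)$*:
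>    - (a) Each $x$ finds the first level-$t$ block $I(x)$ whose last index $e$ satisfies $A_x(e)\le(b+t)\theta$. If there is none, $x$ belongs to no part in this pass. Let $\mu(x)$ be the last index of the left half of $I(x)$.
>    - (b) Let $y_0(x)$ be the minimum of $A_x(\mu(x))$ and of $w(x,z)+A_z(\mu(x))$ over all edges $(x,z)$ inside $C$.
>    - (c) Run Search, where a part consists of the vertices of $C$ with the same block $I(x)$. Each $x$ with $y(x)\le8\Delta$ stores $(\mu(x),y(x))$.
> 4. Output the forests of all the searches.

There are $1+L(B+1)\le\lambda(B+1)$ searches. Each produces one in-forest whose paths have length at most $8\Delta$, and adds at most one record to each list. The number of steps is small, and disjoint clusters do not interact.

**Records are realized by few new hops.** We claim that a record $(j,\ell)$ stored at $x$ in the $k$-th search is realized by a walk of length at most $\ell$ from $x$ to some $p_{j'}$ with $j'\le j$, consisting of at most $2k$ new hops.

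For the first search, follow its forest to the root, which lies on $S$. For a later search, follow its forest from $x$ to the root $x'$. This root is in the same part as $x$, so $\mu(x')=\mu(x)$. The value $y_0(x')$ comes from an earlier record of index at most $\mu(x)$, possibly preceded by one edge. The claim follows by induction and Claim D.1.

**Records are accurate.** We prove the following by induction on $t$. Once all passes with first coordinate less than $t$ are complete, every $\rho$-hop walk inside $C$ from $x$ to $p_i$ of length $r\le4\Delta$ satisfies
$$A_x(\mathrm{end}_t(i))\le r+t\theta. \tag{2}$$
For $t=0$, this is the effect of step 2.

Assume (2) for $t$. Fix such a walk $x_0,x_1,\dots,x_k=p_i$, and let $I$ be the level-$t$ block containing $i$. If $i$ is in the right half of $I$, then $\mathrm{end}_{t+1}(i)=\mathrm{end}_t(i)$ and there is nothing to prove. So suppose that $i$ is in the left half, and put $\mu=\mathrm{end}_{t+1}(i)$.

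Let $r_j$ be the length of the walk from position $j$ onwards, and let $b_j=\lceil r_j/\theta\rceil$. The numbers $b_j$ lie in $\{0,\dots,B\}$ and are nonincreasing in $j$. We show by induction on $b$ that after pass $(t,b)$, every position $j$ with $b_j=b$ satisfies
$$A_{x_j}(\mu)\le r_j+(t+1)\theta. \tag{3}$$

Every suffix of the walk is a $\rho$-hop walk. So if $b_j=b$, then (2) gives $A_{x_j}(\mathrm{end}_t(i))\le(b+t)\theta$. Hence, in pass $(t,b)$, the block $I(x_j)$ exists and either precedes $I$ or equals $I$.

*Case 1: $I(x_j)$ precedes $I$.* Its last index is less than $\mu$, so
$$A_{x_j}(\mu)\le(b+t)\theta<r_j+(t+1)\theta.$$
Thus (3) already holds at the start of the pass.

*Case 2: $I(x_j)=I$.* Let $j'\ge j$ be the largest position such that all of the positions $j,\dots,j'$ have value $b$ and block $I$. We claim that
$$y_0(x_{j'})\le r_{j'}+(t+1)\theta.$$
If $j'=k$, this holds because $p_i$ stores $(i,0)$ and $i\le\mu$. Otherwise, position $j'+1$ either has $b_{j'+1}<b$ or falls under Case 1. In both situations it satisfies (3) at the start of the pass, and the edge $(x_{j'},x_{j'+1})$ gives the claimed bound in step 3(b).

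The subwalk from position $j$ to position $j'$ is a $\rho$-hop walk inside one part. Therefore
$$y(x_j)\le r_j+(t+1)\theta\le4\Delta+\lambda\theta\le8\Delta.$$
So $x_j$ stores $(\mu,y(x_j))$, and (3) holds.

Taking $j=0$ in (3) proves (2) for $t+1$. Finally, $\mathrm{end}_L(i)=i$. So the vertex $u$ in the lemma holds a record $(j,\ell)$ with $j\le i$ and $\ell\le r+\lambda\theta$. The walk realizing this record has at most $2\lambda(B+1)$ new hops, as required. ∎
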